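\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[OT2,T1]{fontenc}
\usepackage{hyperref}

\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\divv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
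\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Second descent on Prym varieties and cyclic algebras over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\ell$ be an odd prime, $k$ a number field with $[k(\mu_\ell):k]=2$, and $Y$ any curve over $k$ with a rational point $y_0$. Assuming finiteness of Tate--Shafarevich groups, we prove the Hasse principle for a class of generalised Kummer varieties attached to $\mu_\ell$-covers of $Y$. Nothing is assumed about the Galois action on the torsion of the Jacobian, the reduction of $Y$, or root numbers. We apply this to Albert's cyclicity problem. A division algebra of degree $\ell$ over $k(Y)$ which is unramified on $Y$ and split at $y_0$ is cyclic as soon as it is cyclic over $k_v(Y)$ for the places $v$ above $\ell$. Moreover, every element of order $\ell$ in the Tate--Shafarevich group of the Jacobian is the class of a single cyclic algebra of degree $\ell$.
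\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

Swinnerton-Dyer's method finds a rational point on the quotient of a torsor under an abelian variety by finding one on a twist of the torsor. The twist is changed one prime at a time, until the Cassels--Tate pairing leaves no room for the torsor in a finite Tate--Shafarevich group. For Kummer varieties this was done in \cite{SSD05,HS16,Ha19,Mo25}. Harpaz \cite{Ha19} conjectured that the Brauer--Manin obstruction is sufficient for a Kummer surface whenever it is sufficient for the associated $2$-coverings, and proposed to look for a form of the method which is uniform in the Galois action on the torsion.

There are two difficulties. Some Selmer classes cannot be removed by twisting, for instance those which vanish at every place. And the parity of the Selmer rank has to be right. The papers just cited deal with these by prescribing the Galois action on the torsion and asking for places of bad reduction of a special type. In this paper we show that, for Prym varieties, both difficulties can be overcome by choosing the branch locus generically, while the base curve stays arbitrary.

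This is the freedom one has in a classical problem of algebra. A central simple algebra of degree $\ell$ is \textbf{cyclic} if it is split by a cyclic extension of degree dividing $\ell$. Albert's problem asks whether every division algebra of prime degree is cyclic (see \cite{ABGV11}). The answer is classical in degrees $2$ and $3$, and over number fields. Saltman \cite{Sa07} gave a positive answer over function fields of $p$-adic curves in degree $\ell\neq p$. We consider function fields of curves over number fields.

Throughout the paper $\ell$ is an odd prime, and $Y$ is a smooth, projective, geometrically connected curve of genus $g\geq1$ over a number field $k$, with a point $y_0\in Y(k)$ and Jacobian $J$. We identify $H^1(k,J)$ with the group of classes in $\Br(Y)\subseteq\Br(k(Y))$ which vanish at $y_0$. We write $K=k(\mu_\ell)$, and we refer to the following hypothesis:
\begin{quote}
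(F)\quad The $\ell$-primary Tate--Shafarevich groups of abelian varieties over $K$ are finite.
\end{quote}

\begin{thm}\label{t:albert}
Assume \textup{(F)} and $[K:k]=2$. Let $D$ be a central division algebra of degree $\ell$ over $k(Y)$ whose class lies in $\Br(Y)$ and vanishes at $y_0$. If $D$ is cyclic over $k_v(Y)$ for every place $v$ dividing $\ell$, then $D$ is cyclic.
\end{thm}

Our second result makes no assumption on the index. For $a\in H^1(k,J[\ell])$, let $a\cup a\in\Br(k)$ be the cup product defined by the Weil pairing.

\begin{thm}\label{t:sha}
Assume \textup{(F)} and $[K:k]=2$. Let $\alpha\in H^1(k,J)[\ell]$ vanish at the places dividing $\ell$ and at the places of bad reduction of $Y$. Then $\alpha$ is the class of a cyclic algebra of degree $\ell$ over $k(Y)$ if and only if it has a lift $a\in H^1(k,J[\ell])$ with $a\cup a=0$. In particular, every element of $\Sha(J/k)[\ell]$ is the class of a cyclic algebra of degree $\ell$.
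\end{thm}

If $k$ has a real place and $\zeta$ generates $\mu_\ell$, then $K$ is quadratic over $k(\zeta+\zeta^{-1})$. Applying the theorems over the latter field gives the following statement, which covers all pointed curves over $\QQ$.

\begin{cor}
Assume \textup{(F)} and that $k$ has a real place. Then every element of $\Sha(J/k)[\ell]$, and every algebra $D$ as in Theorem~\ref{t:albert} which is cyclic at the places above $\ell$, becomes a single symbol $(u,w)_\ell$ over $k(\mu_\ell)(Y)$.
\end{cor}

Let us describe the strategy. We look for a cover $z^\ell=tf$ of $Y$ which kills $\alpha$, with $f\in k(Y)$ fixed and $t\in k^*$ variable. It is enough to find a rational point on a certain torsor under the Prym variety $B_t$ of this cover. These torsors are the twists of a single one, so we are looking for a rational point on a generalised Kummer variety. The Galois module used for descent is a non-split extension of a permutation module $P$, which comes from the branch points, by $J[\ell]$. We know nothing about $J[\ell]$, but we can make $P$ and the extension class generic.

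A first descent removes the Selmer classes with coefficients in $P$, other than those which come from rational torsion points. We make no attempt to remove the classes with coefficients in $J[\ell]$: their Selmer group stays the same during both descents. Instead, for each unwanted class we create a new class with coefficients in $P$ which prevents it from being divisible. As in \cite{Ha19}, this second descent enlarges a Selmer group in order to shrink the kernel of a pairing. Here the pairing is governed by the generic extension class, so a single Frobenius element controls it. The twisting primes are inert in $K$ and each of them disposes of exactly one class, which is why no parity hypothesis appears.

Several ingredients have earlier sources. The use of $\mu_\ell$-twists over a field which does not contain $\mu_\ell$ goes back to Swinnerton-Dyer's work on diagonal cubic surfaces \cite{SD01}. The related parity argument for dihedral extensions is due to Mazur and Rubin \cite{MR07}, and we follow \cite{MR10} in comparing twists through their local conditions. Acting on one eigenspace at a time by inert primes is Kolyvagin's device. Morgan and Skorobogatov \cite{MS24} exploit a freely chosen branch point in their work on intersections of two quadrics. Killing a class of $\Sha$ in a larger abelian variety is the idea of visibility \cite{CM00}. For recent applications of Swinnerton-Dyer's method see \cite{CSS26,CS26}.

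On the algebraic side, the closest work besides \cite{Sa07} is that of Lieblich, Parimala and Suresh \cite{LPS14}. They deduce period--index bounds over $k(Y)$ from Colliot-Th\'el\`ene's conjecture on zero-cycles. Zero-cycles suffice for that purpose, because the $\ell$-part of the index is unchanged by extensions of degree prime to $\ell$. For cyclicity we need a rational point.

\begin{rem}
We do not settle Harpaz's conjecture, which concerns $\ell=2$ and arbitrary abelian surfaces. We also do not treat algebras which ramify on $Y$, or arbitrary classes over a ground field containing $\mu_\ell$. The results above are conditional on (F), which is used once, in \S\ref{s:end}.
\end{rem}

\section{Main results}\label{s:main}

From now on we \textbf{assume that $[K:k]=2$}, and we let $c$ generate $\Gal(K/k)$. Superscripts $\pm$ denote eigenspaces. We put $k_0=k(J[\ell])$, which contains $K$.

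Let $f\in k(Y)$ be regular away from $y_0$, with a pole of order $r$ prime to $\ell$ at $y_0$, and with reduced zero scheme $\Theta$. For $t\in k^*$ let $\pi:C_t\to Y$ be the smooth projective curve given by $z^\ell=tf$. Since $\pi$ is totally ramified over $y_0$, the map $\pi^*:J\to\Jac(C_t)$ is injective. The \textbf{Prym variety}
\[ B_t=\ker\bigl(\pi_*:\Jac(C_t)\to J\bigr) \]
is therefore connected, and its dual is $B'_t=\Jac(C_t)/\pi^*J$. The group $\mu_\ell$ acts on $B_t$, and $B_t$ is the twist of $B_1$ by $t\in H^1(k,\mu_\ell)$. Through $\pi^*$ we regard $J[\ell]$ as a subgroup of $B_t$, on which $\mu_\ell$ acts trivially.

A class $a\in H^1(k,J[\ell])$ thus defines a torsor $Z_t$ under $B_t$ with an action of $\mu_\ell$, and $Z_t$ is the twist of $Z_1$ by $t$. The \textbf{generalised Kummer variety} $X_a$ is a smooth proper model of $Z_1/\mu_\ell=Z_t/\mu_\ell$.

\begin{define}\label{d:generic}
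Embed $Y$ in $J$ by means of $y_0$. We say that $f$ is \textbf{generic} if $r$ is even, $r\geq 2g+6$, and the following hold.
\begin{enumerate}[(G1)]
\item $\Gal(k_0(\Theta)/k_0)$ is the symmetric group $S_r$.
\item The preimage of $\Theta$ under $[\ell]:J\to J$ is irreducible over $k_0$.
\end{enumerate}
\end{define}

Generic functions exist on every $Y$, and can be chosen subject to local conditions (see the proof of Proposition~\ref{p:global}).

\begin{thm}\label{t:main}
Let $f$ be generic and let $a\in H^1(k,J[\ell])$. Suppose that $X_a$ has points everywhere locally. Then there is a $t\in k^*$ such that the class of $Z_t$ lies in the maximal divisible subgroup of $\Sha(B_t/K)[\ell^\infty]$. If \textup{(F)} holds, then $Z_t(k)\neq\emptyset$. In particular, under \textup{(F)} the variety $X_a$ satisfies the Hasse principle.
\end{thm}

\begin{rem}\label{r:split}
Let $\alpha\in H^1(k,J)$ be the image of $a$, and suppose that $Z_t(k)\neq\emptyset$. Then $\pi^*\alpha=0$ in $H^1(k,\Jac(C_t))$. Since $C_t$ has a rational point over $y_0$, it follows that $\alpha$ vanishes in $\Br(C_t)$. So $\alpha$ is split by $k(Y)(\sqrt[\ell]{tf})$. By Albert's criterion \cite{Al34}, a division algebra of prime degree $\ell$ which is split by an $\ell$-th root of an element of its centre is cyclic. Hence $\alpha$ is the class of a cyclic algebra of degree $\ell$.
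\end{rem}

We prove Theorem~\ref{t:main} in \S\ref{s:points}. To deduce Theorems~\ref{t:albert} and~\ref{t:sha} it then remains to choose $a$ and $f$ so that $X_a$ is everywhere locally soluble. This is done in \S\ref{s:cyclic}.

\section{Preliminaries}\label{s:prelim}

We first factor the descent on $B_t$ into two isogenies and compare their Selmer groups. We then give a criterion for divisibility, and compute the effect of twisting at one prime. The function $f$ is assumed to be generic from Lemma~\ref{l:fields} to the end of \S\ref{s:points}.

\subsection{Two isogenies and their Weil pairings}\label{s:isog}

Let $\sigma$ be a generator of $\mu_\ell(K)$. Over $K$, the cyclotomic ring $\ZZ[\sigma]/(1+\sigma+\dots+\sigma^{\ell-1})$ acts on $B_t$ and $B_t'$. The element $\lambda=\sigma-\sigma^{-1}$ generates its prime above $\ell$, and $c$ sends $\lambda$ to $-\lambda$. We denote the completion at this prime by $O$.

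Let $i:B_t\to B'_t$ be the natural map. It is the polarisation induced by the principal polarisation of $\Jac(C_t)$. The endomorphism $\lambda$ of $\Jac(C_t)$ kills $\pi^*J$ and has image in $B_t$, so it induces a map $j:B'_t\to B_t$ over $K$. The adjoint of $\sigma$ is $\sigma^{-1}$, and hence
\begin{equation}\label{e:ij}
ji=\lambda,\qquad ij=\lambda,\qquad i^\vee=i,\qquad j^\vee=-j,\qquad c(j)=-j .
\end{equation}
Consider the finite Galois modules over $k$
\[ N=\ker i=J[\ell],\qquad P=\ker j,\qquad M=B_t[\lambda],\qquad M'=B'_t[\lambda]. \]
They are fixed by $\mu_\ell$ and so do not depend on $t$. There are exact sequences
\begin{equation}\label{e:seq}
0\to N\to M\xrightarrow{\,i\,}P\to0,\qquad 0\to P\to M'\to N'\to0 .
\end{equation}
Here $j$ identifies $N'$ with $N$ over $K$, and $N'\cong N\otimes\mu_\ell$ over $k$.

By \eqref{e:ij}, the isogenies $i$, $j$ and $\lambda$ give perfect $\mu_\ell$-valued Weil pairings over $K$ on $N\times N$, $P\times P$ and $M'\times M$. They are independent of $t$. We will use three properties.
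\begin{enumerate}[(W1)]
\item On $P\times M$, the third pairing is the second one composed with $i$, up to sign.
\item The pairing on $P\times P$ is $c$-equivariant up to the sign $-1$, because $c(j)=-j$.
\item The pairing on $N\times N$ is the Weil pairing of $J[\ell]$, up to sign.
\end{enumerate}
For (W3), note that the complementary abelian subvarieties $B_t$ and $\pi^*J$ induce opposite pairings on their intersection $N$, and that the polarisation induced on $J$ is $\ell$ times the principal one.

\begin{lem}\label{l:P}
The module $P$ is the permutation module $\FF_\ell^\Theta$ modulo the constant vectors. If $e_\theta\in P$ corresponds to a geometric point $\theta$ of $\Theta$, then the fibre of $M\to P$ over $e_\theta$ is isomorphic over $k(\theta)$ to the fibre of $[\ell]:J\to J$ over $\theta$.
\end{lem}

\begin{proof}
Let $\tilde\theta$ and $\tilde y_0$ be the points of $C_t$ over $\theta$ and $y_0$. The divisor $\tilde\theta-\tilde y_0$ is fixed by $\sigma$, so its class $e_\theta\in B'_t$ lies in $P$. The sum of these divisors is $\divv(z)$. Conversely, suppose that $\sum n_\theta(\tilde\theta-\tilde y_0)=\pi^*D+\divv(w)$. Then $\sigma w/w$ is constant, so $w$ is a power of $z$ times a function on $Y$, and the $n_\theta$ are all congruent modulo $\ell$. The $e_\theta$ therefore span a space of dimension $r-1$.

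The Riemann--Hurwitz formula gives $2\dim B_t=(\ell-1)(2g+r-1)$. Hence $\dim M=2g+r-1$ and $\dim P=r-1$, which proves the first claim. The preimages of $e_\theta$ in $B_t$ are the classes $\tilde\theta-\tilde y_0-\pi^*x$ with $\ell x=\theta-y_0$, which proves the second.
\end{proof}

\begin{lem}\label{l:fields}
Let $E/k$ be a finite Galois extension containing $k_0$, with $[E:k_0]$ a power of $\ell$.
\begin{enumerate}[(1)]
\item We have $\Gal(E(\Theta)/k)=\Gal(E/k)\times S_r$ and $H^0(E,M')=0$.
\item Let $V\subseteq H^1(E,P)$ be a finite subgroup stable under $\Gal(E/k)$. Then evaluation of cocycles defines a Galois extension $E_V/k$ containing $E(\Theta)$, and a Galois equivariant isomorphism
\[ \Gal(E_V/E(\Theta))\cong\Hom(V,P). \]
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion of (1) follows from (G1), since $S_r$ has no non-trivial quotient of odd order. As $\ell\nmid r$, the $S_r$-module $P$ is absolutely simple and is a direct summand of $\FF_\ell^\Theta$. We have $H^0(S_r,P)=0$, and Shapiro's lemma gives $H^1(S_r,P)=0$.

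An element of $H^0(k_0,M')$ is an invariant linear form on $M$. By (G2) and Lemma~\ref{l:P}, such a form is constant on the fibre over $e_\theta$, and so it vanishes on $N$. It is then an invariant form on $P$, and must be zero. Since $\Gal(E/k_0)$ is an $\ell$-group, we also get $H^0(E,M')=0$.

For (2), the vanishing of $H^1(S_r,P)$ shows that $V$ restricts injectively to $E(\Theta)$. Consider the evaluation map from the absolute Galois group of $E(\Theta)$ to $\Hom(V,P)$. It is equivariant for the absolute Galois group of $k$. Its image is an $S_r$-submodule whose elements have no common non-zero kernel vector in $V$. As $P$ is absolutely simple, the map is surjective.
\end{proof}

\subsection{Selmer groups}\label{s:selmer}

For a place $v$ of $k$ put $K_v=K\otimes_kk_v$. For $A=N$ or $M$ define
\[ W_v^t(A)=\ker\bigl(H^1(K_v,A)\to H^1(K_v,B_t)\bigr). \]
For $A=P$ or $M'$ make the same definition with $B'_t$. Let $\Sel_t(A)\subseteq H^1(K,A)$ be the Selmer group defined by these conditions. All these groups are stable under $c$. The group $W_v^t(A)$ depends only on the class of $t$ in $k_v^*/k_v^{*\ell}$. It equals the unramified subgroup $H^1_\ur(K_v,A)$ if $v\nmid\ell$ and $B_t$ has good reduction at $v$.

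By Tate's local duality for abelian varieties \cite[I.3]{Mi06}, the groups $W^t_v(M)$ and $W^t_v(M')$ are exact annihilators of each other, and each of $W^t_v(N)$ and $W^t_v(P)$ is its own annihilator. By (W2), the local pairing on $H^1(K_v,P)$ makes the two eigenspaces of $c$ isotropic and dual to each other.

We use Poitou--Tate duality, often in the form of the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW08}. For a finite module $A$ over a number field $F$, with local conditions $W_w$ and dual conditions on the Cartier dual $A^*$, it reads
\begin{equation}\label{e:GW}
\frac{|\Sel(A)|}{|\Sel(A^*)|}=\frac{|H^0(F,A)|}{|H^0(F,A^*)|}\prod_w\frac{|W_w|}{|H^0(F_w,A)|}.
\end{equation}

The classes which survive a second descent form the subgroups
\begin{align*}
\Sel^\circ_t(N)&=j\bigl(\Sel_t(M')\bigr)\subseteq\Sel_t(N),\\
\Sel^\circ_t(P)&=i\bigl(\Sel_t(M)\bigr)\subseteq\Sel_t(P).
\end{align*}
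Let $T$ be the kernel of $H^1(K,P)\to H^1(K,M')$. By Lemma~\ref{l:fields}, the connecting map identifies $N(K)$ with $T$. The class attached to $n\in N(K)\subseteq B_t(K)$ is the image under $i$ of the Kummer class of $n$ for $\lambda$. Hence $T\subseteq\Sel_t^\circ(P)$ for every $t$.

\begin{lem}\label{l:count}
For every $t\in k^*$ we have
\[ \dim\Sel_t(N)-\dim\Sel^\circ_t(N)=\dim\Sel_t(P)-\dim\Sel_t^\circ(P). \]
\end{lem}

\begin{proof}
Apply \eqref{e:GW} to $M$ over $K$. The local factor at $w$ is the order of the cokernel of $\lambda$ on $B_t(K_w)$, divided by the order of its kernel. This ratio is multiplicative in the endomorphism, and for multiplication by $\ell$ it equals $|\ell|_w^{-\dim B_t}$. Since $\lambda^{\ell-1}$ is $\ell$ times a unit, the product of the local factors is $1$. Moreover $M(K)=N(K)$ and $M'(K)=0$. Thus
\[ \dim\Sel_t(M)=\dim\Sel_t(M')+\dim T. \]
On the other hand, \eqref{e:seq} and the definition of the local conditions give exact sequences
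\begin{gather*}
0\to\Sel_t(N)\to\Sel_t(M)\to\Sel_t^\circ(P)\to0,\\
0\to\Sel_t(P)/T\to\Sel_t(M')\to\Sel^\circ_t(N)\to0 .
\end{gather*}
The lemma follows by comparing dimensions.
\end{proof}

\subsection{The Cassels--Tate pairing}\label{s:CT}

\begin{prop}\label{p:criterion}
Suppose that $\Sel_t^\circ(P)=T$ and that $\Sel^\circ_t(N)$ is generated by $a$. Then the image of $a$ in $\Sha(B_t/K)[\ell^\infty]$ lies in the maximal divisible subgroup.
\end{prop}

\begin{proof}
Let $S$ and $S'$ be the $\ell^\infty$-Selmer groups of $B_t$ and $B'_t$ over $K$. They are $O$-modules with a semilinear action of $c$. Let $\bar a\in S$ be the image of $a$. We may assume that $\bar a\neq0$. The maps $\Sel_t(M)\to S[\lambda]$ and $\Sel_t(M')\to S'[\lambda]$ are surjective, so the hypotheses give
\begin{equation}\label{e:socle}
i(S[\lambda])=0,\qquad j(S'[\lambda])=\FF_\ell\,\bar a .
\end{equation}
If $x=jy$ lies in $S[\lambda]$, then $\lambda y=ix=0$. Therefore
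\begin{equation}\label{e:socle2}
S[\lambda]\cap\lambda S\subseteq S[\lambda]\cap jS'=\FF_\ell\,\bar a .
\end{equation}
If $S$ is infinite, its maximal divisible subgroup is non-zero, so it contains $\bar a$ by \eqref{e:socle2} and we are done.

Suppose that $S$ is finite. Then $S$ and $S'$ are the $\ell$-primary Tate--Shafarevich groups, and the Cassels--Tate pairing $\langle\,,\rangle:S\times S'\to\QQ/\ZZ$ is perfect and invariant under $c$. Since $i$ is a polarisation, the pairing $\langle x,iy\rangle$ on $S$ is antisymmetric \cite{Fl90}. Its kernel is $\ker i$, which equals $S[\lambda]$ by \eqref{e:socle}.

By \eqref{e:socle2}, the $O$-module $Q=S/S[\lambda]\cong\lambda S$ is cyclic. Choose a generator $e$ which is an eigenvector of $c$, and put $O^+=\ZZ_\ell[\lambda^2]$. Then $Q=O^+e+O^+\lambda e$. The two summands are orthogonal, because $c$ acts on them with opposite signs. Each is isotropic, because it is cyclic, $O^+$ acts by self-adjoint operators, and $\ell$ is odd. So the pairing vanishes, and $iS=0$.

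It follows that $\lambda S'=ijS'=0$, and then \eqref{e:socle} shows that $jS'$ has order $\ell$. As $j^\vee=-j$, the pairing $\langle jx,y\rangle$ is non-degenerate on the group $S'/\ker j$, which has order $\ell$. The element $c$ acts on this group by $\pm1$, and so it preserves the pairing. But $cj=-jc$, so $c$ also changes the sign of the pairing. This is a contradiction.
\end{proof}

\subsection{Twisting at one prime}\label{s:twist}

Fix $t_0\in k^*$. Let $\Sigma$ be a finite set of places of $k$ containing the archimedean places, those above $\ell$, and those of bad reduction for $B_{t_0}$. Let $H/k$ be the maximal abelian extension of exponent $\ell$ unramified outside $\Sigma$.

Class field theory gives the following. Let $s_v\in k_v^*$ for $v\in\Sigma$, and let $q\notin\Sigma$ be a prime whose Frobenius in $\Gal(H/k)$ is the inverse of the product of the Artin symbols of the $s_v$. Then there is an $s\in k^*$ such that
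\begin{equation}\label{e:cft}
\begin{gathered}
s\in s_vk_v^{*\ell}\ \text{ for }v\in\Sigma,\qquad \val_q(s)\equiv1\pmod\ell,\\
\val_v(s)\equiv0\pmod\ell\ \text{ for }v\notin\Sigma\cup\{q\}.
\end{gathered}
\end{equation}
For $t=t_0s$, the variety $B_t$ has good reduction outside $\Sigma\cup\{q\}$.

\begin{lem}\label{l:ramified}
Let $q\notin\Sigma$ and suppose that $\ell\nmid\val_q(t/t_0)$.
\begin{enumerate}[(1)]
\item We have $W_q^t(M')\cap H^1_\ur(K_q,M')=0$.
\item If $H^0(K_q,M')=H^0(K_q,P)$, then $W^t_q(N)=H^1_\ur(K_q,N)$.
\end{enumerate}
\end{lem}

\begin{proof}
Inertia at $q$ acts on $B'_t[\ell^\infty]$ through a surjection onto $\mu_\ell$. Let $F$ be a finite unramified extension of a completion of $K$ above $q$. Then $B'_t(F)[\ell^\infty]=M'(F)$, and hence $B'_t(F)/\lambda=M'(F)$. This group does not lose elements when $F$ grows, which proves (1).

Under the hypothesis of (2), the group $W^t_q(N)$ consists of the Kummer classes for $i$ of points of $P$. These classes are unramified, because $i^{-1}(P)=M$ is unramified at $q$. Thus $W^t_q(N)\subseteq H^1_\ur(K_q,N)$. Each side is its own annihilator, so they are equal.
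\end{proof}

The next proposition will serve for both descents.

\begin{prop}\label{p:step}
Let $\psi:\Sel_{t_0}(M')\to\FF_\ell$ be a non-zero linear form which is an eigenvector of $c$. Then there is a $t\in k^*$ with the following properties.
\begin{enumerate}[(1)]
\item $\Sel_t(N)=\Sel_{t_0}(N)$.
\item If $\psi$ vanishes on the image of $\Sel_{t_0}(P)$, then $\dim\Sel_t(P)=\dim\Sel_{t_0}(P)+1$. Otherwise $\dim\Sel_t(P)=\dim\Sel_{t_0}(P)-1$.
\item $\Sel^\circ_t(N)\supseteq j(\ker\psi)$.
\item $\Sel_t^\circ(P)\subseteq\Sel^\circ_{t_0}(P)$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\psi\circ c=\eta\psi$ with $\eta=\pm1$.

\emph{Choice of a field.} Let $E$ be the compositum of $k_0$, $H$ and the extensions of $k_0$ cut out by the classes in $\Sel_{t_0}(N)$. Lemma~\ref{l:fields} applies to $E$. Since $H^0(E,M')=0$, the group $\Sel_{t_0}(M')$ restricts injectively to $E$. Its image in $H^1(E,N')$ is zero. Its preimage $V\subseteq H^1(E,P)$ therefore fits into an exact sequence of $\Gal(E/k)$-modules
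\[ 0\to N'\to V\to\Sel_{t_0}(M')\to0 , \]
in which the first map is the connecting map of \eqref{e:seq}.

\emph{Choice of a Frobenius element.} Take $\varphi_0\in\Gal(E/k)$ of $2$-power order which restricts to $c$. It acts on $\mu_\ell$ by $-1$, so its eigenspaces $N^+$ and $N^-$ are dual under the Weil pairing of $J$. Hence $N'^+$ and $N'^-$ have the same dimension $d\leq g$.

There is a permutation $\rho\in S_r$ of order prime to $\ell$ such that
\[ \dim P^{\eta}=d+1,\qquad\dim P^{-\eta}=d. \]
Indeed, $\dim P^+$ is the number of cycles of $\rho$ minus one, and $\dim P^-$ is the number of cycles of even length. For $\eta=1$, take $d$ transpositions and two cycles of odd length. For $\eta=-1$, take an $r$-cycle if $d=0$, and otherwise $d-1$ transpositions and two more cycles of even length. The two unspecified lengths can be made prime to $\ell$: as $r\geq2g+6$, the first of them has two possible values at most $5$ which are distinct and non-zero modulo $\ell$.

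Lift $(\varphi_0,\rho)$ to an element $\varphi_1\in\Gal(E_V/k)$ of the same order $m$, which is prime to $\ell$. We define an element $h\in\Hom(V,P)$ commuting with $\varphi_1$ by the following requirements.
\begin{itemize}
\item It maps $V^{-\eta}$ to $P^{-\eta}$, and restricts to an isomorphism $N'^{-\eta}\to P^{-\eta}$.
\item It maps $V^\eta$ to $P^\eta$, and $N'^\eta$ isomorphically onto a hyperplane $U^\eta$. The induced map $\Sel_{t_0}(M')^\eta\to P^\eta/U^\eta\cong\FF_\ell$ is $\psi$.
\item It vanishes on the other isotypic components of $V$ under $\varphi_1$.
\end{itemize}
Put $U=U^\eta\oplus P^{-\eta}$ and $\varphi=h\varphi_1$, so that $\varphi^m=mh$. By Chebotarev's theorem there is a prime $q\notin\Sigma$, unramified in $E_V$, with Frobenius $\varphi$. It is inert in $K$ and splits in $H$. Choose $s$ as in \eqref{e:cft} with all $s_v=1$, and put $t=t_0s$. The local conditions for $t$ and $t_0$ then agree away from $q$.

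\emph{Localisation at $q$.} Let $F$ be the completion of $E(\Theta)$ at the chosen place above $q$. It is unramified of degree $m$ over $k_q$, so restriction from $K_q$ to $F$ is injective on the cohomology of our modules. In particular
\begin{equation}\label{e:locN}
\loc_q\Sel_{t_0}(N)=0.
\end{equation}
We identify $H^1_\ur(K_q,P)$ with $P^+\oplus P^-$ by restricting to $F$, evaluating at Frobenius and dividing by $m$. This identification respects the signs. For a class $x\in V$, the same recipe gives $h(x)$.

Consequently, the connecting map from $H^0(K_q,N')=N'^+\oplus N'^-$ to $H^1(K_q,P)$ is injective and has image $U$. Moreover, lifting $x\in\Sel_{t_0}(M')$ to $V^+\oplus V^-$, we see that
\begin{equation}\label{e:locx}
\begin{gathered}
\loc_qx\text{ is the image of some }x_q\in H^1_\ur(K_q,P),\\
\text{and }x_q\in U\text{ if and only if }\psi(x)=0 .
\end{gathered}
\end{equation}

\emph{Proof of (1) and (3).} Since the connecting map is injective, Lemma~\ref{l:ramified}(2) applies and gives (1). If $\psi(x)=0$, then $\loc_qx=0$ by \eqref{e:locx}, so that $x\in\Sel_t(M')$. This gives (3).

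\emph{Proof of (2).} Put $W=W^t_q(P)$. It is the preimage of $W^t_q(M')$, so Lemma~\ref{l:ramified}(1) gives $W\cap H^1_\ur(K_q,P)=U$. In particular $W$ contains $H^1_\ur(K_q,P)^{-\eta}$. As $W$ is isotropic, $W^\eta$ is unramified, and hence $W^\eta=U^\eta$. It follows that $\Sel_t(P)^\eta$ is the kernel of $\psi$ on $\Sel_{t_0}(P)^\eta$.

By (W2), the groups $\Sel_t(P)^{\pm}$ are Selmer groups over $k$ for the Cartier dual modules $P$ and $P\otimes\mu_\ell$, with dual local conditions. The condition of sign $\eta$ has lost one dimension at $q$. By \eqref{e:GW}, the difference $\dim\Sel(P)^\eta-\dim\Sel(P)^{-\eta}$ drops by one when we pass from $t_0$ to $t$. Together with the description of $\Sel_t(P)^\eta$, this proves (2).

\emph{Proof of (4).} Let $y\in\Sel_t(M)$, and choose $x\in\Sel_{t_0}(M')$ with $\psi(x)\neq0$. The local pairings of $x$ and $y$ vanish away from $q$, and hence also at $q$ by reciprocity. By (W1), the class $\loc_q(iy)$ is orthogonal to $x_q$. It lies in $W$, so it is orthogonal to $U$ as well. Since $U$ and $x_q$ span $H^1_\ur(K_q,P)$, the class $\loc_q(iy)$ is unramified.

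The map $H^1_\ur(K_q,M)\to H^1_\ur(K_q,P)$ is surjective. So $\loc_qy$ is the sum of an unramified class and the image of some $n_q\in H^1(K_q,N)$. By \eqref{e:locN} and Poitou--Tate duality, there is an $n\in H^1(K,N)$ which satisfies the local conditions away from $q$ and for which $\loc_qn-n_q$ is unramified. Then $y-n\in\Sel_{t_0}(M)$, and $iy=i(y-n)$ lies in $\Sel_{t_0}^\circ(P)$.
\end{proof}

\section{Rational points on generalised Kummer varieties}\label{s:points}

We prove Theorem~\ref{t:main} in three steps. We may assume that $a\neq0$, and we regard $a$ as an element of $H^1(K,N)^+$.

\subsection{Twists with points everywhere locally}

\begin{prop}\label{p:els}
If $X_a$ has points everywhere locally, then $a\in\Sel_t(N)$ for some $t\in k^*$.
\end{prop}

\begin{proof}
The $k_v$-points of $X_a$ are Zariski dense, and $Z_1\to Z_1/\mu_\ell$ is a $\mu_\ell$-torsor over a dense open set. So for each $v$ there is an $s_v\in k_v^*$ such that $Z_{s_v}(k_v)\neq\emptyset$.

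Take $t_0=1$ in \S\ref{s:twist}, and let $\Sigma$ contain the places where $a$ is ramified. Apply Lemma~\ref{l:fields} to $E=k_0H$ and $V=N'\subseteq H^1(E,P)$. The group $\Gal(E_V/k)$ acts on $M'$, and $h\in\Hom(N',P)$ acts by $x\mapsto x+h(\bar x)$, where $\bar x\in N'$ is the image of $x$.

Since $K\cap H=k$, there is a $\varphi_1\in\Gal(E_V/K)$ which acts trivially on $\Theta$ and has the image in $\Gal(H/k)$ required for \eqref{e:cft}. For $\varphi=h\varphi_1$, the operator $\varphi-1$ on $M'$ induces a linear map $(N')^{\varphi_1}\to P$. This map is the restriction of $h$ plus a map independent of $h$. As $\dim P\geq2g$, we can choose $h$ to make it injective. Then $(M')^\varphi=P$.

Let $q\notin\Sigma$ have Frobenius $\varphi$, and let $t=s$ be as in \eqref{e:cft}. At $v\in\Sigma$, the class $a$ lies in $W_v^t(N)$ by the choice of $s_v$. At every other place $a$ is unramified and $W^t_v(N)=H^1_\ur(K_v,N)$, by Lemma~\ref{l:ramified}(2) if $v=q$ and by good reduction otherwise.
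\end{proof}

\subsection{First descent}

\begin{prop}\label{p:first}
If $a\in\Sel_{t_0}(N)$, then there is a $t\in k^*$ such that $\Sel^\circ_t(P)=T$ and $a\in\Sel^\circ_t(N)$.
\end{prop}

\begin{proof}
Suppose that $\Sel_{t_0}(P)\neq T$. Then $\Sel_{t_0}(P)$ has non-zero image in $\Sel_{t_0}(M')$, and some eigenform $\psi$ does not vanish on this image. Proposition~\ref{p:step} lowers the dimension of $\Sel(P)$ without changing $\Sel(N)$. Repeating this, we reach a $t$ with $\Sel_t(P)=T$ and $a\in\Sel_t(N)$. Then $\Sel^\circ_t(P)=T$, and Lemma~\ref{l:count} gives $\Sel_t^\circ(N)=\Sel_t(N)$.
\end{proof}

\subsection{Second descent}

\begin{prop}\label{p:second}
Suppose that $\Sel^\circ_{t_0}(P)=T$ and $a\in\Sel^\circ_{t_0}(N)$. Then there is a $t\in k^*$ such that $\Sel_t^\circ(P)=T$ and $\Sel^\circ_t(N)$ is generated by $a$.
\end{prop}

\begin{proof}
Suppose that $a$ does not generate $\Sel^\circ_{t_0}(N)$. Then $j^{-1}(\FF_\ell a)$ is a proper $c$-stable subspace of $\Sel_{t_0}(M')$, and it contains the image of $\Sel_{t_0}(P)$. Choose a non-zero eigenform $\psi$ which vanishes on this subspace, and apply Proposition~\ref{p:step}.

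By (3) we have $a\in\Sel_t^\circ(N)$, and by (4) we have $\Sel^\circ_t(P)=T$. By (1) and (2), the group $\Sel(N)$ is unchanged and $\Sel(P)$ has gained one dimension. Lemma~\ref{l:count} now gives
\[ \dim\Sel_t^\circ(N)=\dim\Sel^\circ_{t_0}(N)-1, \]
and we conclude by induction.
\end{proof}

\subsection{Proof of the main theorem}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Propositions~\ref{p:els}, \ref{p:first} and~\ref{p:second}, applied in turn, give a $t\in k^*$ which satisfies the hypotheses of Proposition~\ref{p:criterion}. So the class of $Z_t$ lies in the maximal divisible subgroup of $\Sha(B_t/K)[\ell^\infty]$. Under (F) this subgroup is zero. The class of $Z_t$ in $H^1(k,B_t)$ is then killed both by $\ell$ and by $[K:k]=2$, and so $Z_t(k)\neq\emptyset$. The Lang--Nishimura lemma, applied to $Z_t\dashrightarrow X_a$, gives a rational point on $X_a$.
\end{proof}

\section{Cyclic algebras}\label{s:cyclic}

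In this section we construct $a$ and $f$ from local cyclic structures. For a field $F\supseteq k$ and a function $f\in F(Y)$ as in \S\ref{s:main}, we write $C$ for the curve $z^\ell=f$ and $B$ for its Prym variety. Let $\delta:J(F)\to H^1(F,N)$ be the Kummer map. If $x\in\Jac(C)(F)$ and $\ell x'=\pi_*x$, then $x-\pi^*x'$ lies in $B(\overline F)$. Taking its coboundary, we see that
\begin{equation}\label{e:norm}
\delta\bigl(\pi_*\Jac(C)(F)\bigr)\ \text{ maps to zero in }H^1(F,B).
\end{equation}

\subsection{Twisted vector bundles}

Let $\alpha\in H^1(F,J)[\ell]$. We call a closed point $p$ of $Y_F$ \textbf{split} if $\alpha(p)=0$ in $\Br(F(p))$. The point $y_0$ is split. Let $J_\alpha\subseteq J(F)$ be the subgroup generated by $\ell J(F)$ and the divisors of degree zero supported on split points.

Represent $\alpha$ by a cocycle $(L_\gamma)$ of line bundles on $Y_{\overline F}$, rigidified at $y_0$. A \textbf{twisted sheaf} is a coherent sheaf $\cE$ on $Y_{\overline F}$ with a continuous family of isomorphisms $\gamma\cE\cong\cE\otimes L_\gamma$ satisfying the cocycle condition. Up to a sign convention, these are the usual $\alpha$-twisted sheaves. We recall three standard facts.
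\begin{itemize}
\item Twisted vector bundles of rank $\ell$ exist if the index of $\alpha$ over $F(Y)$ divides $\ell$.
\item Twisted vector bundles of the same rank are isomorphic at the generic point.
\item Over a non-split point, a twisted torsion sheaf has length divisible by $\ell$ at each geometric point.
\end{itemize}

Let $\cE$ be a twisted vector bundle of rank $\ell$, and put $d(\cE)=[\det\cE]-(\deg\cE)y_0\in J(\overline F)$. Choose $x$ with $\ell x=d(\cE)$. Then $L_\gamma-\gamma x+x$ is a cocycle with values in $N$. Its class $a(\cE)\in H^1(F,N)$ lifts $\alpha$.

\begin{lem}\label{l:bundles}
\begin{enumerate}[(1)]
\item If $\cE$ and $\cE'$ are twisted vector bundles of rank $\ell$, then $a(\cE)-a(\cE')\in\delta(J_\alpha)$.
\item If $\alpha$ vanishes on $C$, then there is a twisted vector bundle $\cE'$ of rank $\ell$ such that $a(\cE')$ maps to zero in $H^1(F,B)$.
\end{enumerate}
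\end{lem}

\begin{proof}
For (1), we have $a(\cE)-a(\cE')=\delta(d(\cE')-d(\cE))$. The determinant of a generic isomorphism between $\cE$ and $\cE'$ has an $F$-rational divisor, whose multiplicities at non-split points are divisible by $\ell$. Hence $d(\cE')-d(\cE)\in J_\alpha$.

For (2), there is an $L\in\Jac(C)(\overline F)$ with $\gamma L-L=\pi^*L_\gamma$. Rigidifying $L$ at the point over $y_0$ makes $\cE'=\pi_*L$ a twisted vector bundle. Since $f$ has simple zeros, $\det\pi_*\cO_C$ is a multiple of $y_0$. So $d(\cE')$ is the norm of $L$. If $\ell x=d(\cE')$, then $L-\pi^*x$ lies in $B(\overline F)$, and its coboundary is the cocycle defining $a(\cE')$.
\end{proof}

\begin{define}\label{d:cyclic}
Let $F$ be a non-archimedean completion of $k$, and let $a\in H^1(F,N)$ have image $\alpha\in H^1(F,J)$. We say that $a$ is \textbf{admissible} if $\alpha$ is the class of a cyclic algebra of degree $\ell$ over $F(Y)$, and $a\in a(\cE)+\delta(J_\alpha)$ for a twisted vector bundle $\cE$ of rank $\ell$.
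\end{define}

By Lemma~\ref{l:bundles}(1), the choice of $\cE$ does not matter. If $\alpha=0$, then $J_\alpha=J(F)$ and every lift of $\alpha$ is admissible.

\subsection{Splitting covers over local fields}

Fix a local parameter at $y_0$, defined over $k$. Let $\mathbb A_r$ be the affine space of functions which are regular away from $y_0$ and have a pole of order $r$ at $y_0$ with leading coefficient $1$.

\begin{prop}\label{p:local}
Let $F$ be a non-archimedean completion of $k$ and let $a\in H^1(F,N)$ be admissible. For every sufficiently large $r$ prime to $\ell$, there is a non-empty open set of $f\in\mathbb A_r(F)$ with simple zeros such that $a$ maps to zero in $H^1(F,B)$. In particular $a\cup a=0$.
\end{prop}

\begin{proof}
The group $J(F)/\ell$ is finite. So there is a finite set $\Pi$ of split points other than $y_0$ such that $\delta(J_\alpha)$ is generated by classes of divisors supported on $\Pi\cup\{y_0\}$.

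It suffices to find one $f\in\mathbb A_r(F)$ with simple zeros which vanishes on $\Pi$ and for which $\alpha$ vanishes on $C$. Indeed, divisors supported on branch points are norms from $C$. So \eqref{e:norm} and Lemma~\ref{l:bundles} show that $a$ maps to zero in $H^1(F,B)$. The torsors defined by $a$ form a smooth family as $f$ varies, so the same holds for all nearby $f$. The last assertion follows from (W3) and the isotropy of the kernel of $H^1(F,N)\to H^1(F,B)$.

Call a function $u\in F(Y)^*$ \emph{good} if $u(p)$ is not an $\ell$-th power in $F(p)$ for all but finitely many non-split points $p$. If $\alpha$ is split by $\sqrt[\ell]u$, then $u$ is good. Conversely, suppose that $f$ is good. Then $\alpha$ vanishes at almost all closed points of $C$, since a local extension of degree $\ell$ kills Brauer classes of order $\ell$. By Lichtenbaum's theorem \cite{Li69}, the pairing $\Br(C)\times\Pic(C)\to\QQ/\ZZ$ has trivial left kernel, and so $\alpha$ vanishes on $C$. We construct a good $f$ in three steps.

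\emph{There is a good function $f_0$ whose zeros and poles are split.} If $\alpha=0$, take $f_0=1$. Otherwise write $\alpha=(\chi,u)$, where $\chi$ defines a cyclic cover $Y'\to Y_F$ of degree $\ell$. Since $\alpha$ vanishes on $Y'$, every non-split point $p$ is inert in $Y'$. The vanishing of the residue of $\alpha$ at $p$ then gives $\ell\mid\val_p(u)$. So the non-split part of $\divv(u)$ is the push-forward of a divisor $D'$ on $Y'$.

Write $D'=D_1-D_2+\divv(w)$, where $D_1$ and $D_2$ are general members of very ample linear systems. A general member does not contain two geometric points of one fibre. Its closed points therefore have the same residue fields as their images, and these images are split. Let $f_0$ be $u$ divided by the norm of $w$. Its divisor is supported on split points, and it is good because $\alpha=(\chi,f_0)$.

\emph{There is a good function $f_1$ which is regular away from $y_0$, vanishes on $\Pi$, and has only split zeros.} Let $\Pi'$ be the union of $\Pi$ and the poles of $f_0$ other than $y_0$. Let $\cA$ be an Azumaya algebra of degree $\ell$ and class $\alpha$ on $Y_F$. For large $n$, the bundle $\cA(ny_0-\Pi')$ is globally generated of rank greater than $1$, and so has a nowhere vanishing section. Its reduced norm is a non-zero function $w$ for a general choice of the section. This function is regular away from $y_0$ and vanishes on $\Pi'$. At any other zero $p$ of $w$, the algebra $\cA(p)$ has a non-zero element which is not invertible, so $p$ is split. Take $f_1=f_0w^{\ell e}$ with $e$ large.

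\emph{Perturbation.} For large $r$, choose $h\in\mathbb A_r(F)$ which has simple zeros and vanishes on $\Pi$, and put
\[ f=h+\varepsilon^{-\ell}f_1=\varepsilon^{-\ell}f_1\cdot(1+\varepsilon^\ell h/f_1),\qquad\varepsilon\in F^*. \]
Then $f$ lies in $\mathbb A_r(F)$ and vanishes on $\Pi$. It has simple zeros for all but finitely many $\varepsilon$.

The poles of $h/f_1$ are split. At a split point, $\alpha$ vanishes on an \'etale neighbourhood with trivial residue extension. By the inverse function theorem and Krasner's lemma, all points of $Y(\overline F)$ in a small disc around such a point are split. Outside a union of such discs around its poles, $h/f_1$ is bounded. So for small $\varepsilon$, the value of $1+\varepsilon^\ell h/f_1$ is an $\ell$-th power at every non-split point. Hence $f$ is good.
\end{proof}

\subsection{Proof of the cyclicity theorems}

\begin{prop}\label{p:global}
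Assume \textup{(F)}. If $a\in H^1(k,N)$ is admissible at every finite place, then its image $\alpha\in H^1(k,J)$ is the class of a cyclic algebra of degree $\ell$ over $k(Y)$.
\end{prop}

\begin{proof}
Let $S$ be a finite set of places containing the archimedean ones and those above $\ell$. Take it so large that $a$ is unramified outside $S$, that $Y$ has a smooth projective model $\cY$ over $\cO_S$, and that the chosen parameter generates the conormal bundle of $y_0$ in $\cY$. Choose an even $r\geq2g+6$, prime to $\ell$, which is large enough for Proposition~\ref{p:local} at the finite places of $S$.

Consider the universal zero scheme $\Theta$ over $\mathbb A_r$. Its geometric monodromy group is $S_r$, as for the hyperplane sections of any curve in characteristic zero \cite[III.1]{ACGH85}. Its preimage under $[\ell]$ is an affine bundle over the geometrically irreducible curve $[\ell]^{-1}(Y\setminus\{y_0\})$, and so is geometrically irreducible. As in \cite{Ek90}, the Lang--Weil estimate then allows us to force (G1) and (G2) by congruence conditions at finitely many primes outside $S$ which split in $k_0$. By strong approximation, there is a generic $f\in\mathbb A_r(k)$ which is a section of $\cO_\cY(ry_0)$ and lies in the open sets of Proposition~\ref{p:local} at the finite places of $S$.

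We claim that $a$ maps to zero in $H^1(k_v,B)$ for every $v$. For finite $v\in S$ this holds by construction, and for archimedean $v$ it holds because $\ell$ is odd. If $v\notin S$, then $\loc_va=\delta(x)$ for some $x\in J(k_v)$. The reduction of $f$ has a pole of order $r$ at $y_0$. It thus defines a totally ramified cover of the special fibre, whose norm map on Jacobians has connected kernel. By Lang's theorem, the reduction of $x$ is the norm of a divisor of degree zero on this cover. We move this divisor into the \'etale locus and lift it to $C$ by Hensel's lemma. The kernel of reduction on $J(k_v)$ is $\ell$-divisible, so $x\in\pi_*\Jac(C)(k_v)+\ell J(k_v)$. The claim now follows from \eqref{e:norm}.

Hence $Z_1$ and $X_a$ have points everywhere locally. We conclude by Theorem~\ref{t:main} and Remark~\ref{r:split}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:albert}]
Let $\alpha$ be the class of $D$. It has index $\ell$, so there is a twisted vector bundle $\cE$ of rank $\ell$ over $k$. At a finite place $v\nmid\ell$, the algebra $D\otimes k_v(Y)$ is either split or a division algebra of prime degree different from the residue characteristic. In the latter case it is cyclic by Saltman's theorem \cite{Sa07}. At the places above $\ell$ it is cyclic by assumption. So $a(\cE)$ is admissible at every finite place, and Proposition~\ref{p:global} applies.
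\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sha}]
Suppose that $\alpha$ is the class of a cyclic algebra of degree $\ell$, and let $\cE$ be a twisted vector bundle of rank $\ell$. Then $a=a(\cE)$ is admissible at every finite place. By Proposition~\ref{p:local}, the class $a\cup a\in\Br(k)[\ell]$ vanishes locally, and hence it vanishes.

Conversely, let $a$ be a lift of $\alpha$ with $a\cup a=0$. By Proposition~\ref{p:global}, it suffices to show that $a$ is admissible at each finite place $v$ where $\alpha$ is non-zero. At such a place $v\nmid\ell$, and $Y$ has a smooth projective model over $\cO_v$. The Brauer group of this model is trivial, so taking the residue along the special fibre gives $\alpha_v=(\chi,\varpi)$. Here $\varpi$ is a uniformiser and $\chi$ defines an \'etale cyclic cover $\cY'$ of the model. In particular $\alpha_v$ is cyclic.

Let $\cE$ be a twisted vector bundle of rank $\ell$ over $k_v$, and write $\loc_va=a(\cE)+\delta(x)$. Each of the three classes in this equation has square zero. The cup product is symmetric and $\ell$ is odd, so $a(\cE)\cup\delta(x)=0$. Up to sign this is the Tate pairing of $\alpha_v$ and $x$, which is the value of the Brauer class $\alpha_v$ on $x$ \cite{Li69}. Hence $\chi$ vanishes on the reduction of $x$.

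By class field theory for the special fibre and Hensel's lemma, $x$ is a norm from the generic fibre of $\cY'$, modulo $\ell J(k_v)$. The push-forward of a closed point of that generic fibre is either a split point or $\ell$ times a point. So $x\in J_\alpha$, and $a$ is admissible at $v$.

Finally, if $\alpha\in\Sha(J/k)[\ell]$, then any lift of $\alpha$ is admissible at every finite place, and Proposition~\ref{p:global} applies directly.
\end{proof}

\begin{thebibliography}{ABGV11}

\bibitem[Al34]{Al34} A.~A.~Albert, On normal Kummer fields over a non-modular field, \emph{Trans. Amer. Math. Soc.} 36 (1934).

\bibitem[ACGH85]{ACGH85} E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris, \emph{Geometry of algebraic curves I}, Springer, 1985.

\bibitem[ABGV11]{ABGV11} A.~Auel, E.~Brussel, S.~Garibaldi and U.~Vishne, Open problems on central simple algebras, \emph{Transform. Groups} 16 (2011).

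\bibitem[CSS26]{CSS26} J.-L.~Colliot-Th\'el\`ene, F.~Scavia and A.~Skorobogatov, Zero-cycles on surfaces dominated by products of hyperelliptic curves, arXiv:2607.18906.

\bibitem[CS26]{CS26} J.-L.~Colliot-Th\'el\`ene and A.~Skorobogatov, Hasse principles from BSD for small Selmer corank, arXiv:2612.02859.

\bibitem[CM00]{CM00} J.~Cremona and B.~Mazur, Visualizing elements in the Shafarevich--Tate group, \emph{Experiment. Math.} 9 (2000).

\bibitem[Ek90]{Ek90} T.~Ekedahl, An effective version of Hilbert's irreducibility theorem, \emph{S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989}, Birkh\"auser, 1990.

\bibitem[Fl90]{Fl90} M.~Flach, A generalisation of the Cassels--Tate pairing, \emph{J. reine angew. Math.} 412 (1990).

\bibitem[Ha19]{Ha19} Y.~Harpaz, Second descent and rational points on Kummer varieties, \emph{Proc. London Math. Soc.} 118 (2019).

\bibitem[HS16]{HS16} Y.~Harpaz and A.~Skorobogatov, Hasse principle for Kummer varieties, \emph{Algebra Number Theory} 10 (2016).

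\bibitem[Li69]{Li69} S.~Lichtenbaum, Duality theorems for curves over $p$-adic fields, \emph{Invent. Math.} 7 (1969).

\bibitem[LPS14]{LPS14} M.~Lieblich, R.~Parimala and V.~Suresh, Colliot-Th\'el\`ene's conjecture and finiteness of $u$-invariants, \emph{Math. Ann.} 360 (2014).

\bibitem[MR07]{MR07} B.~Mazur and K.~Rubin, Finding large Selmer rank via an arithmetic theory of local constants, \emph{Ann. of Math.} 166 (2007).

\bibitem[MR10]{MR10} B.~Mazur and K.~Rubin, Ranks of twists of elliptic curves and Hilbert's tenth problem, \emph{Invent. Math.} 181 (2010).

\bibitem[Mi06]{Mi06} J.~S.~Milne, \emph{Arithmetic duality theorems}, second edition, 2006.

\bibitem[Mo25]{Mo25} A.~Morgan, Hasse principle for Kummer varieties in the case of generic $2$-torsion, 2025.

\bibitem[MS24]{MS24} A.~Morgan and A.~Skorobogatov, Hasse principle for intersections of two quadrics via Kummer surfaces, arXiv:2407.16459.

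\bibitem[NSW08]{NSW08} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number fields}, second edition, Springer, 2008.

\bibitem[Sa07]{Sa07} D.~Saltman, Cyclic algebras over $p$-adic curves, \emph{J. Algebra} 314 (2007).

\bibitem[SSD05]{SSD05} A.~Skorobogatov and P.~Swinnerton-Dyer, $2$-descent on elliptic curves and rational points on certain Kummer surfaces, \emph{Adv. Math.} 198 (2005).

\bibitem[SD01]{SD01} P.~Swinnerton-Dyer, The solubility of diagonal cubic surfaces, \emph{Ann. Sci. \'Ecole Norm. Sup.} 34 (2001).

\end{thebibliography}

\end{document}
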